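\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Mob}{Mob}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Rot}{Rot}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}

\title{Singly degenerate Kleinian groups in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
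\subjclass[2020]{30F40, 22E40 (Primary), 20F65, 57M50 (Secondary)}
\keywords{Kleinian group, degenerate group, domain of discontinuity, bending, flat conformal structure}

\begin{document}

\begin{abstract}
Call a non-elementary Kleinian group acting on $S^n$ singly degenerate if its domain of discontinuity is contractible and has compact quotient. For $n=2$ such groups were found by Bers. We prove that they exist for every $n\ge4$, and that they can be taken isomorphic to fundamental groups of closed hyperbolic $n$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed hyperbolic surface. The limit set of a quasi-Fuchsian representation of $\pi_1(\Sigma)$ is a Jordan curve, and each of the two complementary discs covers a copy of $\Sigma$. Bers \cite{Bers} discovered that in a limit of such representations one disc can disappear while the other survives. These singly degenerate groups were the first examples of finitely generated, geometrically infinite Kleinian groups.

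The notion makes sense in all dimensions. We call a non-elementary discrete group $\Gamma<\Isom(\HH^{n+1})$ \emph{singly degenerate} if its domain of discontinuity $\Omega(\Gamma)\subset S^n$ is contractible and $\Omega(\Gamma)/\Gamma$ is compact.

\begin{question}\label{q-main}
Are there singly degenerate groups with $n\ge3$? In particular, can the fundamental group of a closed hyperbolic $n$-manifold act on $S^n$ as one?
\end{question}

To our knowledge no example was known for any $n\ge3$. We show that the answer is yes for all $n\ge4$ (see Theorem~\ref{thm-final} and Corollary~\ref{cor-final}).

\begin{theoremA}\label{thm-main}
For every $n\ge4$ there are a closed hyperbolic $n$-manifold $M$ and a discrete faithful representation $\pi_1(M)\to\Isom^+(\HH^{n+1})$ whose entire domain of discontinuity is equivariantly homeomorphic to $\widetilde M=\HH^n$.
\end{theoremA}

The case $n=3$ remains open, and our examples contain parabolic elements; see Section~\ref{sec-further}.

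Bers' argument depends on the Beltrami equation and on Teichm\"uller space, and neither is available here. We remove the second side of the limit set directly, by drawing a dense family of thin tubes in it.

\bigskip
\noindent{\bf Sketch of the construction:}
A fibered hyperbolic $3$-manifold yields a finitely generated free Kleinian group $F$ that is normalized by a translation and whose limit set lies in $Z\cup\{\infty\}$, for a round cylinder $Z\subset\R^n$. Adjoin one more generator $s$. An image $\gamma(Z)$ is a tube around a circle, pinched at its \emph{tip} $\gamma(\infty)$.

Suppose that the tip of one tube lies inside another tube, at the repelling fixed point of a hyperbolic element $g$ of the corresponding conjugate of $F$. Then an arbitrarily small change of $s$, followed by a high power of $g$, unfolds the end of the first tube into a new one. The new tube has definite length and is as thin as we like, and we can aim it and place its tip at another fixed point. Repeating this, we make the end of $Z$ follow any path in $\Omega(F)/F$. In the limit it is dense in the complement of a prescribed neighbourhood of a necklace of round balls.

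To each ball of the necklace we attach the group of a compact hyperbolic $n$-orbifold with geodesic boundary. Together with $F$ and $s$, these groups generate a bending deformation of a uniform lattice in $\Isom(\HH^n)$. The translates of the balls form one component of the domain of discontinuity, and the tubes leave no room for another.

\bigskip
\noindent{\bf A historical note:}
Geometrically infinite groups in higher dimensions are surveyed by Kapovich \cite{Kap07}. The classical examples are built from fibers of hyperbolic $3$-manifolds, by Kapovich--Potyagailo \cite{KP}, Bowditch--Mess \cite{BM} and Kapovich \cite{Kap95}. Our group $F$ is of this kind, and the idea of combining a fibration with an accidental parabolic goes back to \cite{Kap95}. Later examples include the fiber groups of Italiano--Martelli--Migliorini \cite{IMM}, and the free and surface groups without Cannon--Thurston maps of Dular \cite{Dular} and Ray \cite{Ray}. None of these papers produces a contractible domain of discontinuity with compact quotient. Bending is due to Thurston and, in the form used here, to Johnson--Millson \cite{JM}. Necklaces of round balls were used to build Kleinian groups by Gromov--Lawson--Thurston \cite{GLT}, among others. The new ingredient is the mechanism for steering the end of $F$, together with a combination theorem that allows this end to pass through itself.

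\bigskip
\noindent{\bf Organization of the paper:}
Section~\ref{sec-prel} fixes notation and constructs a free group with limit set in a cylinder. Section~\ref{sec-switch} equips it with the hyperbolic elements used for steering. Section~\ref{sec-routes} contains the combination theorem and the inductive step. The necklace is built in Section~\ref{sec-necklace}, and Theorem~\ref{thm-main} is proved in Section~\ref{sec-main}. Section~\ref{sec-further} records consequences and questions.

\section{Preliminaries}\label{sec-prel}

\subsection{M\"obius maps}
Throughout, $n\ge4$ and $\Mob$ is the M\"obius group of $S^n=\R^n\cup\{\infty\}$. Lines count as circles. We write $x=(x_1,x^\perp)$, let $e_1$ be the first basis vector, and put
\[
\ell=\R e_1\cup\{\infty\},\qquad \mu(x)=\frac1{1+|x^\perp|^2}.
\]
For $u\in\Mob$ and $x\in\R^n$ let $\|u'(x)\|=|u'(x)|/(1+|ux|^2)$. The chordal distance satisfies
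\begin{equation}\label{eq-chord}
\operatorname{dist}(ux,uy)^2=|x-y|^2\,\|u'(x)\|\,\|u'(y)\|.
\end{equation}
The \emph{tip} of $u$ is $u(\infty)$, and its \emph{width} is $\wid(u)=\sup_{y\in\R e_1}\|u'(y)\|$. If $u(\ell)$ stays in a compact set of circles, then $u$ is a similarity preserving $\ell$, of ratio comparable to $\wid(u)$, followed by an element of a compact subset of $\Mob$. An element is \emph{purely hyperbolic} if it is conjugate to $x\mapsto\lambda x$ with $\lambda>1$.

We use the following known results.

\begin{theorem}\label{thm-quoted}\mbox{}
\begin{enumerate}
\item \textup{(Wise \cite{Wise}, Agol \cite{Agol})} Let $G<\Isom(\HH^3)$ be a non-uniform lattice and let $t\in G$ have infinite order. Then some torsion-free, orientation-preserving subgroup $G_1$ of finite index has a homomorphism to $\Z$ that is injective on $G_1\cap\langle t\rangle$ and has finitely generated free kernel.
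\item \textup{(Bergeron--Haglund--Wise \cite{BHW}, with Scott's criterion \cite{Scott})} Let $G<SO_0(n,1)$ be a torsion-free subgroup of finite index in the group of $\Z[\sqrt2]$-points for the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Let $G'<G$ be convex cocompact. Then every compact subset of $\HH^n/G'$ embeds in $\HH^n/G''$ for some $G''\supset G'$ of finite index in $G$.
\item \textup{(Hall \cite{Hall})} Cyclic subgroups of free groups are separable.
\end{enumerate}
\end{theorem}

For (1), recall that $G$ is virtually RFRS and virtually fibered. The first property gives, in a finite cover, a cohomology class that is non-zero on a power of $t$. Fibered classes form an open set, so we may add a small multiple of this class to a fibered one.

We shall often use that a connected manifold stays connected when we remove a closed set $K$ having an open neighbourhood $U$ with $U\sm K$ connected. This applies to tubular neighbourhoods of arcs and regular neighbourhoods of graphs, and to locally finite disjoint families of such sets $K$.

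\subsection{Tube groups}

\begin{defn}
A \emph{tube group} is a finitely generated, non-abelian free, discrete, orientation-preserving group $F<\Mob$ that is normalized by a translation $t\ne1$ along $\ell$, and such that for some $R$ the set
\[
\widehat E=\{(x,z)\in\R^n\times[0,\infty):|x^\perp|^2+z^2\ge R^2\}\cup\{\infty\}
\]
is disjoint from its images under $F\sm\{1\}$. We put
\[
Z=\{x\in\R^n:|x^\perp|<R\},\qquad E=\R^n\sm Z,\qquad V=\Omega(F)/F,
\]
and write $[x]$ for the $F$-orbit of $x$. For a discrete group $\Gamma\supset F$ let
\[
\mu_\Gamma(x)=\sup_{\gamma\in\Gamma}\mu(\gamma x)|\gamma'(x)|.
\]
\end{defn}

\begin{lemma}\label{lem-tube}
For all sufficiently large $R\ge1$ the following hold.
\begin{enumerate}
\item $\langle t\rangle$ acts properly on $V$. The $F$-translates of $E$ lie in $\Omega(F)$ and are locally finite there.
\item $\mu_\Gamma$ is a $\Gamma$-invariant conformal density, locally bounded on $\Omega(\Gamma)$.
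\item There is $A\ge2$ with $\mu_F\le\frac A2\mu$ on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\langle F,t\rangle$ that does not move $\widehat E$ off itself lies in $\langle t\rangle$. So $\langle F,t\rangle=F\rtimes\langle t\rangle$ is discrete, and it has the same limit set as $F$. In particular $\infty\in\Lambda(F)$. The set $E$ is a union of half-spaces. Hence a translate of $E$ that meets a given compact subset of $\Omega(F)$ contains a round ball of definite size, and only finitely many disjoint translates can do so. This proves (1).

The number $\mu(\gamma x)|\gamma'(x)|$ is the maximum of the Poisson kernel $z/(z^2+|x-y|^2)$ over $(y,z)\in\gamma^{-1}\mathfrak h$, where $\mathfrak h=\R e_1\times\{1\}$. Since $\mathfrak h/\langle t\rangle$ is compact, $\mathfrak h$ lies within bounded distance of the convex hull of $\Lambda(F)$. Thus $\Gamma\mathfrak h$ accumulates at infinity only on $\Lambda(\Gamma)$, which gives (2). An orbit of $\langle F,t\rangle$ meets $\widehat E$ in at most one orbit of $\langle t\rangle$. So $|y^\perp|$ and $z$ are bounded on $F\mathfrak h$, which gives (3).
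\end{proof}

\begin{prop}\label{prop-F0}
There are linear subspaces $\R e_1\subset\Pi\subset\R^3\subset\R^n$, with $\dim\Pi=2$, and a tube group $F_0$ preserving $S^3=\R^3\cup\{\infty\}$, with the following property. Every direction in $\Pi$ is a limit of directions $b-a$, where $a,b$ are the fixed points of a purely hyperbolic element of $F_0$. Moreover $\Omega(F_0)$ is connected.
\end{prop}

\begin{proof}
Take an orientable hyperbolic $3$-manifold of finite volume with a cusp and with non-empty compact geodesic boundary (see \cite{FMP}), and let $\pi$ be its fundamental group. Regard $\HH^3$ as a round ball $X\subset S^3$, and let $\pi$ act on $S^n$ by Poincar\'e extension. The universal cover is the complement in $X$ of a family of half-spaces. Let $2d>0$ be the least distance between two of them.

The closed $d$-neighbourhood of each half-space is the intersection of $X$ with a round ball of $S^n$ orthogonal to $S^3$. These balls have disjoint interiors and are locally finite off $\Lambda(\pi)$. Two of them are tangent at a point of $X$. Move this point to $\infty$, so that the two balls become $\{x_1\le0\}$ and $\{x_1\ge1\}$.

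The reflections in all the balls generate a free product $G^r$ of groups of order two, with the common exterior as a fundamental domain. Hence $G=G^r\rtimes\pi$ is discrete and acts faithfully. A small neighbourhood of $\infty$ meets no third ball and is moved off itself by $\pi\sm\{1\}$. So for large $R$, the set $\widehat E$ is moved off itself by every element of $G$ outside the dihedral group of the two tangent balls. Let $t$ be a non-trivial translation in this dihedral group.

The same construction with $d=0$ shows that $G$ is isomorphic to a non-uniform lattice in $\Isom(\HH^3)$. Let $F_0$ be the kernel given by Theorem~\ref{thm-quoted}(1). It meets the dihedral group trivially and is normalized by a power of $t$, so it is a tube group. Its limit set is a proper closed subset of $S^3$ and therefore does not separate $S^n$.

The sphere $\partial X$ is symmetric about $\{x_1=\frac12\}$. The connected set $\Lambda(\pi)\subset\partial X$ meets $\{x_1=0\}$ and $\{x_1=1\}$, so it contains a point with $x_1=\frac12$. Let $\Pi\ni e_1$ be parallel to the tangent plane of $\partial X$ there. The circles bounding our half-spaces accumulate at this point, and their planes converge to the tangent plane. Each circle is the limit set of a cocompact Fuchsian subgroup of $\pi$, which meets $F_0$ in a non-trivial normal subgroup of a subgroup of finite index. Hence the fixed pairs of purely hyperbolic elements of $F_0$ are dense among pairs of points of the circle.
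\end{proof}

\section{Switches and ribbons}\label{sec-switch}

\subsection{Switches}
Let $g$ be purely hyperbolic, with repelling point $a\in\R^n$ and attracting point $b\in\R^n$. A \emph{$g$-pair} consists of circles $C\ni a$ and $C'\ni b$ that are tangent at these points to a third circle $L$ through $a$ and $b$. The directions of $C$ at $a$ and of $C'$ at $b$ then differ by the reflection $\sigma_g$ in $(b-a)^\perp$. The pair is \emph{skew} if $C$ and $C'$ do not lie on a common $2$-sphere.

\begin{defn}
A \emph{switch} of a tube group $F$ consists of a purely hyperbolic $g\in F$, a \emph{gate} $N=Z\cap\{\alpha<x_1<\alpha'\}$, bounded and containing $a$ and $b$, and a \emph{zone} $K\subset\Omega(F)$. The zone is $\langle g\rangle$-invariant with compact quotient, and
\[
fK\cap(K\cup E)=\emptyset\qquad\text{for all }f\in F\sm\langle g\rangle.
\]
A $g$-pair \emph{fits} the switch if:
\begin{enumerate}
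\item each of $C,C'$ meets $\ol N$ in one arc, which enters and leaves transversally through the lateral boundary;
\item these two arcs and $L$, with $a,b$ removed, lie in the interior of $K$;
\item $L$ and all $g^iC$, $g^iC'$ with $i\ne0$ lie in a compact subset of $Z$.
\end{enumerate}
\end{defn}

As $|i|\to\infty$ the circles $g^iC$ and $g^iC'$ converge to $L$, $a$ or $b$. So fitting is an open condition on $g$-pairs. The conjugate of a switch by a power of $t$ is a switch.

\begin{prop}\label{prop-switches}
Let $\epsilon>0$, and let $\mathcal D$ be a compact set of pairs $(\xi,\xi')$ of unit vectors with $e_1,\xi,\xi'$ linearly independent. There are a tube group $F$, with $\Omega(F)$ connected, and finitely many switches of $F$ with the following property. For each $(\xi,\xi')\in\mathcal D$, one of the switches has $|\sigma_g\xi-\xi'|<\epsilon$ and is fitted by the $g$-pair of straight lines with directions $\xi$ and $\sigma_g\xi$.
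\end{prop}

\begin{proof}
We first treat one pair $(\xi,\xi')$. Conjugate $F_0$ by an orthogonal map fixing $e_1$, so that $\xi-\xi'\in\Pi$ and the normal to $\Pi$ in $\R^3$ is orthogonal to $e_1,\xi,\xi'$. This is possible because $n\ge4$, and it gives $\xi\notin\R^3$. By Proposition~\ref{prop-F0} there is a purely hyperbolic $g\in F_0$ with $|\sigma_g\xi-\xi'|<\epsilon$.

Let the direction of the line $C\ni a$ range over a small compact neighbourhood of $\xi$, and let $C'$ be the line paired with it. The circles $C,L,C'$ meet $S^3$ only in $\{a,b,\infty\}$. Thus $L$ and the $g^iC,g^iC'$ with $i\ne0$ lie in one compact subset of $\R^n$, and we enlarge $Z$ to contain it. There is also a compact $K'\subset\Omega(F_0)$ such that the interior of $\langle g\rangle(K'\cup E)$ contains $(C\cup L\cup C')\sm\{a,b,\infty\}$. Only finitely many elements of $F_0$ fail to move $K'\cup E$ off itself. By Theorem~\ref{thm-quoted}(3) there is a characteristic subgroup $F'<F_0$ of finite index such that those among them outside $\langle g\rangle$ are also outside $\langle g\rangle F'$. Then
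\begin{equation}\label{eq-sep}
\text{every }f\in F'\sm\langle g\rangle\text{ moves }\langle g\rangle(K'\cup E)\text{ off itself.}
\end{equation}
The group $F'$ is a tube group, and the least positive power of $g$ in $F'$ will be our switch. By compactness, finitely many such groups, say $j$ of them, serve all of $\mathcal D$.

Next we place these groups side by side. In $\R^{n-1}$ choose five points and a line through each, so that these five lines and the ten lines joining the points are pairwise non-parallel. On each of the five lines mark a cluster of $j$ points very near the given point. A direction is nearly parallel to at most one of the fifteen lines, and that line concerns at most two clusters. So for any two directions there is a cluster with this property: the lines in these directions through any of its points miss all other marked points by a definite amount. Dilate the configuration by a large factor $D$, and translate a copy of the $i$-th group so that its axis lies over the $i$-th point of each cluster. Call the resulting groups $F_1,\dots,F_{5j}$, and their cylinders $Z_i$.

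By ping-pong they generate their free product $F$, which is a tube group. Ping-pong also shows that the connected open set
\[
\Omega_i=\Omega(F_i)\sm F_i\cdot\bigcup_{k\ne i}\ol Z_k
\]
is moved off itself by $F\sm F_i$. The union of the $F$-translates of the $\Omega_i$ is connected, and we claim that it is all of $\Omega(F)$. Otherwise some orbit in $\Omega(F)$ contains points $x_k\in\ol Z_{i_k}$, for all $k\ge0$, with $i_{k+1}\ne i_k$ and $x_{k+1}=f_kx_k$ for some $f_k\in F_{i_k}$. Lemma~\ref{lem-tube}(3) for $F_{i_k}$ gives $|f_k'(x_k)|\ge cD^2\ge2$, with $c$ independent of $D$. This contradicts Lemma~\ref{lem-tube}(2) for $F$.

Take the cylinder $Z$ of $F$ to contain all $\ol Z_i$. To each $F_i$ assign the compact set of those of its directions for which both lines miss the other cylinders by a definite amount. Every pair in $\mathcal D$ is still served by some $F_i$. Choose $N$ so long that these lines leave it laterally. By \eqref{eq-sep}, the sets $(L\cup((C\cup C')\cap\ol N))\sm\{a,b\}$ lie in $\Omega_i$. Let $K$ be a small invariant closed neighbourhood of the union of their translates under the cyclic group of the switch. It is a zone, by \eqref{eq-sep} and because $K\cup E\subset\Omega_i$.
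\end{proof}

Given a tube group, with $R$ and $A$ as in Lemma~\ref{lem-tube}, put
\[
Z^+=\{x:|x^\perp|\le(4A+2)R\}\cup\{\infty\}.
\]
Say that $x\in\R^n$ is \emph{close for} $u\in\Mob$ if $\|u'(x)\|\le A\mu(x)$. Applying \eqref{eq-chord} to $x$ and its projection to $\ell$ gives
\begin{equation}\label{eq-close}
\operatorname{dist}(ux,u(\ell))^2\le A\wid(u)\qquad\text{if $x$ is close for $u$.}
\end{equation}
The next lemma says that a thin tube passes through a switch without meeting itself.

\begin{lemma}\label{lem-cross}
Let $(C,C')$ be a skew $g$-pair fitting a switch, let $q\in C'\sm\{b\}$, and let $\epsilon'>0$. There is $\delta>0$ such that the following hold whenever $m>1/\delta$, $\wid(u)<\delta$, $u(\ell)$ is within $\delta$ of $C$, and $g^mu(\infty)$ is within $\delta$ of $q$.
\begin{enumerate}
\item The sets $g^iu(Z^+)$, $i\in\Z$, are pairwise disjoint. Every finite point of $Z^+$ is close for every $g^iu$.
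\item If $x$ is close for $u,gu,\dots,g^mu$, and $ux$ and $g^mux$ both lie in $N$, then $ux\in K\sm F\cdot E$.
\item If in addition $x\in Z^+$, then $\mu_F(ux)|u'(x)|<\epsilon'\mu(x)$.
\end{enumerate}
Furthermore, if $m\to\infty$, $u(\ell)\to C$, $g^mu(\infty)\to q$ and $\wid(u)$ stays bounded, then $g^mu(\ell)\to C'$ and $\wid(g^mu)\to0$.
\end{lemma}

\begin{proof}
Use coordinates in the target in which $g(y)=\lambda y$, so that $a=0$ and $b=\infty$. Consider sequences as in the last sentence. The tip of $u$ is $\lambda^{-m}q_m$ with $q_m\to q$. The composition of $u$ with inversion at its tip is a similarity, of ratio $\kappa$ comparable to $\wid(u)$. So for finite $x\in Z^+$,
\[
ux=\lambda^{-m}q_m+z,\qquad z=|z|^2(\omega+r\xi+O(\kappa)),\qquad|u'(x)|=\kappa|z|^2.
\]
Here $r\in\R$, and the vectors $\omega\perp\xi$ depend only on $u$ and converge. In the limit $L$ has direction $\xi$, $C$ lies in the span of $\xi$ and $\omega$, and $C'$ is the line $q+\R\xi$. Since the pair is skew, $\xi,\omega,q$ are linearly independent. Since $b\notin C$, $|z|$ is bounded for small $\kappa$.

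The circle $g^iu(\ell)$ passes through $\lambda^{i-m}q_m$ in direction $\xi$, with curvature comparable to $\lambda^{-i}$. Hence it converges to $g^jC$ if $i=j$ is fixed, to $g^jC'$ if $i-m=j$ is fixed, and to $L$ if $i$ and $m-i$ both tend to $+\infty$. The similarity belonging to $g^mu$ has ratio $\lambda^{-m}\kappa$. This proves the last sentence. For the rest it suffices to show that (1)--(3) hold eventually when also $\kappa\to0$.

Suppose that $\lambda^{-m}q_m+z=\lambda^i(\lambda^{-m}q_m+z')$ with $i\ge1$, where we allow $z=0$ or $z'=0$. Apply bounded linear functionals dual to $\xi,\omega,q_m$. The $\omega$-coordinate and the $q_m$-coordinate give
\[
|z|^2=(1+O(\kappa))\lambda^i|z'|^2,\qquad(\lambda^i-1)\lambda^{-m}=O(\kappa)|z|^2.
\]
The second equation shows that $z\ne0$ and that $|z|=(1+O(\kappa))\lambda^i|z'|$. With the first it gives $\lambda^i=1+O(\kappa)$, which is false for small $\kappa$.

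The direction of $z$ is bounded away from $\R q$, so $|ux|\ge c|z|$. Therefore $|u'(x)|/|ux|=O(\kappa)$ on $Z^+$. This quantity does not change when $u$ is replaced by $g^iu$, and it dominates the spherical derivative. This completes (1) and shows that $\wid(g^iu)\to0$ uniformly in $i$. It also gives (3) once (2) is known, because $\mu_F$ is $g$-invariant and $K/\langle g\rangle$ is compact.

For (2), choose $\rho>\lambda$ so large that $C\subset\{|y|<\rho\}$, $C'\subset\{|y|>1/\rho\}$, and $J=\{1/\rho\le|y|\le\rho\}$ contains the complement of $N$. By \eqref{eq-close}, $ux$ approaches $C$ and $g^mux$ approaches $C'$. So $g^iux\in J$ for some $i$, and any such $i$ is within a bounded distance of $[0,m]$. By \eqref{eq-close} again, such points $g^iux$ subconverge to a point of $g^j(C\cap\ol N)$ with $i=j$, or of $g^j(C'\cap\ol N)$ with $i=m+j$, or of $L$. The limit lies in the interior of $K$, so $ux\in K$. The limit lies in $Z$ unless $j=0$, and in that case $g^iux\in N$ by assumption. Thus no $\langle g\rangle$-translate of $ux$ lies in $E$. Since $K$ is a zone, no $F$-translate does.
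\end{proof}

\subsection{Ribbons}\label{sec-ribbon}
Given points $y_k\in\R^n$, let $C_k$ be the circle through $y_{k-1},y_k,y_{k+2}$. Then $y_k$ lies on $C_{k-2},C_k,C_{k+1}$. In our construction $C_{k-2}$ will carry a switch at $y_k$ that turns $C_k$ into $C_{k+1}$. We require:
\begin{itemize}
\item[(G)] $C_k$ and $C_l$ are disjoint if $|k-l|>3$, and lie on no common $2$-sphere if $1\le|k-l|\le3$. The three tangent directions at $y_k$ are linearly independent.
\end{itemize}
Perturb the zigzag $y_k=(k,(-1)^k,0,\dots,0)$ generically, keeping it periodic with a large period. The circles have bounded size, so (G) amounts to finitely many generic conditions, and it holds. We may also assume that the line through $y_0,y_1$ meets the circles $C_k$, $k\ge0$, only at these two points, with independent tangents there. Likewise some ray from $y_{-1}$, transverse to the zigzag, misses this line and all $C_k$ with $k\ge1$. Fix this template.

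We lay the part $k\ge-1$ of the template along a smooth embedded arc $\alpha$, parametrized by length. Choose an orthonormal frame field $\Phi$ with $\Phi e_1=\alpha'$, and a $\vartheta$-Lipschitz scale function $d$. Put $\tau_{k+1}=\tau_k+d(\tau_k)$, and let $O_k$ be the open ball of radius $\vartheta d(\tau_k)$ about
\[
\alpha(\tau_k)+d(\tau_k)\Phi(\tau_k)(y_k-ke_1).
\]
We require $\alpha$ to end with a straight segment on which $\Phi$ is constant and $d$ is $\vartheta$ times the distance to the endpoint. Elsewhere $d$ is positive. Here $\vartheta$ is a small constant depending only on the template, and $d$ is small compared with the geometry of $(\alpha,\Phi)$. Then blocks of consecutive balls are close to similar copies of the template, and circles with distant indices are disjoint. So (G) holds, uniformly up to similarity, for all choices of $y_k\in\ol O_k$.

We call $(O_k)$ a \emph{ribbon}, and the endpoint of $\alpha$ its \emph{end}. A circle is \emph{$k$-admissible} if it meets $O_{k-1},O_k,O_{k+2}$. Let $\cR_j$ be the closure of the union of the $k$-admissible circles with $k\ge\max(j,0)$.

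A ribbon can be \emph{prolonged} along any arc that leaves its end straight ahead and finishes with a straight segment. Indeed, stop decreasing $d$ at a tiny value and keep it constant until the new final segment. This retains as many of the old balls as we wish, and the new circles lie as near the added arc as we wish. Only the tail of the old ribbon that is still in use needs to be disjoint from the added arc.

Let $\mathcal D$ be a compact set as in Proposition~\ref{prop-switches} containing all pairs $(\xi,\xi')$ such that $(e_1,\xi,\xi')$ is congruent to a triple of tangents of $C_{k-2},C_k,C_{k+1}$ at $y_k$, for points $y_l\in\ol O_l$ of a ribbon. Choose $\epsilon$ as follows. If a circle passes through $y_k\in O_k$, $y_{k+1}\in O_{k+1}$ and the centre of $O_{k+3}$, then every circle through $y_k,y_{k+1}$ whose direction at $y_k$ differs from it by less than $2\epsilon$ is $(k+1)$-admissible. \emph{From now on $F$ is the group given by Proposition~\ref{prop-switches} for this $\mathcal D$ and $\epsilon$.}

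\begin{lemma}\label{lem-aim}
Let $C_{k-2}$ and $C_k$ be admissible circles meeting at $y\in O_k$, and let $y'\in O_{k+1}$. Suppose that $u(\ell)\to C_{k-2}$ and $\wid(u)\to0$, with the tip of $u$ staying away from $y$. Then eventually there is a switch $(g,N,K)$, with $u(N)\to\{y\}$, which has the following property. Let $(C,C')$ be the image under $u$ of a $g$-pair, with $C$ sufficiently near $C_k$ and $C'$ passing sufficiently near $y'$. Then $C'$ is $(k+1)$-admissible, and the $g$-pair is skew and fits the switch. The required nearness is independent of $u$. If $u^{-1}(y)\to\infty$, then $[K]$ leaves every compact subset of $V$.
\end{lemma}

\begin{proof}
Near $y$, the map $u^{-1}$ is almost a similarity of large ratio that takes the direction of $C_{k-2}$ to $\pm e_1$. It takes $C$ and $C'$ to circles that are almost straight lines. Apply Proposition~\ref{prop-switches} to the directions of $C_k$ and of the circle through $y$, $y'$ and the centre of $O_{k+3}$. Conjugate the switch by a power of $t$ to bring it within bounded distance of $u^{-1}(y)$. Uniformity follows because $\mathcal D$ is compact and fitting is open. Skewness follows from (G), and the last statement from Lemma~\ref{lem-tube}(1).
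\end{proof}

\section{Routes}\label{sec-routes}

\subsection{A combination theorem}
Let $\Delta=F*\langle s\rangle$ act on $S^n$ through a choice of $s\in\Mob$. Let $D^+=\{|x|\ge R_+\}\cup\{\infty\}$ with $R_+$ large, and suppose that the open ball $D^-=s(S^n\sm D^+)$ lies in $E\sm D^+$. Klein's combination theorem does not apply, because $D^+$ contains the two ends of $Z$. A route is a way of finding room for these ends in $V$.

Given switches $(g_k,N(g_k),K_k)$ and positive integers $m_k$, for $k\ge0$, define
\begin{gather*}
\gamma_{-2}=\gamma_{-1}=1,\quad\gamma_0=s,\quad\eta_k=\gamma_{k-2}^{-1}\gamma_k,\quad\gamma_{k+1}=\gamma_{k-2}\,g_k^{m_k}\eta_k,\\
N_{-1}=D^-,\qquad N_k=\gamma_{k-2}(N(g_k)),\qquad Y_k=\gamma_k^{-1}(N_{k-1}),\\
\Out_k=\{x:\gamma_kx\notin N_{k-1}\cup N_k\},\qquad\In_k=\{x:\gamma_kx\in N_k,\ \gamma_{k+1}x\in N_k\}.
\end{gather*}
The first condition on these data is the following.
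\begin{itemize}
\item[(R1)] $\ol N_{k-1}\cap\ol N_k=\emptyset$, $\gamma_k(\infty)\in N_k$, $g_k^{m_k}(S^n\sm N(g_k))\subset N(g_k)$, and $Y_{k+1}\supset\{|x|\le k\}$.
\end{itemize}
It implies that $Y_{k+1}=Y_k\sqcup\Out_k\sqcup\In_k$, and that these bounded sets exhaust $\R^n$. Note that $Y_0=S^n\sm D^+$. Let $h_x\in\Delta$ be $s$ on $Y_0$, $\gamma_k$ on $\Out_k$, and $\eta_k$ on $\In_k$. Put
\[
p(x)=\begin{cases}[h_x(x)],&x\in Y_0\cup Z,\\ [x],&x\in D^+\sm Z,\end{cases}\qquad\quad\chi(x)=\frac{\mu_F(h_x(x))\,|h_x'(x)|}{\mu(x)}.
\]
Let $S_k=\{\gamma_kx:x\in\Out_k\text{ is close for }\gamma_k\}$ and $K_k^\circ=[K_k\sm F\cdot E]$.

Let $T$ be the Bass--Serre tree with vertex set $\Delta/F$ and edge set $\Delta$, in which $\gamma$ joins $\gamma F$ to $\gamma s^{-1}F$. Put $\hat g_k=\gamma_{k-2}g_k^{m_k}\gamma_{k-2}^{-1}$, so that $\gamma_{k+1}=\hat g_k\gamma_k$. Let $T_0$ be the edge $\gamma_0$, and let $T_{k+1}=T_k\cup\hat g_kT_k$. Since $\hat g_k$ fixes $\gamma_{k-2}F$, each $T_k$ is a finite subtree containing the vertex $F$ and the edges $\gamma_0,\dots,\gamma_k$.

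\begin{defn}
The data form a \emph{route} if (R1) and the following hold for all $k$.
\begin{itemize}
\item[(R2)] Finite points of $Z^+$ are close for $\gamma_k$. The set $S_k$ lies in $\Omega(F)$ and embeds in $V$, and $[S_k]$ misses $p(Y_k\cup(D^+\sm Z))$.
\item[(R3)] The sets $K_k^\circ$ are pairwise disjoint, and $K_k^\circ$ misses $[S_l]$ for $l\le k+1$. Conclusions (1) and (2) of Lemma~\ref{lem-cross} hold for $g_k$, $u=\eta_k$ and $m=m_k$.
\item[(R4)] For every edge $\delta\ne\gamma_k$ of $T_k$, the map $\delta^{-1}\gamma_k$ sends $(\ol Z\cup\{\infty\})\sm Y_k$ into $Y_k$.
\item[(R5)] $\chi<\frac12$ on $Y_0\cup Z$. If $y\in Z\cap(\Out_{k+1}\cup\In_{k+1})$ and $x\in Y_k\cup\Out_k$, then $A\chi(y)<\|h_x'(x)\|$.
\end{itemize}
\end{defn}

By (R2) and (R3), $p$ embeds $Z\cap\Out_k$ in $[S_k]$ and $Z\cap\In_k$ in $K_k^\circ$, and $p$ is injective on $S^n$.

\begin{prop}\label{prop-comb}
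Suppose that we are given a route. If $\gamma\in\Delta$ and neither $[x]$ nor $[\gamma x]$ lies in the image of $p$, then $\gamma\in F$.
\end{prop}

\begin{proof}
Fix $x\in S^n$. We assign a vertex of $T$ to each edge $\delta$. Put $y=\delta^{-1}x$. The assigned vertex is $\delta F$ if $y\in D^+\sm Z$, and $\delta h_y^{-1}F$ otherwise. If the assigned vertex is $\delta_1F$, then $[\delta_1^{-1}x]=p(y)$. Since $p$ is injective and $F$ acts freely on $\Omega(F)\cup F\cdot\infty$, distinct edges receive distinct vertices. By hypothesis, the vertices $F$ and $\gamma^{-1}F$ are assigned to no edge.

Give $\delta$ rank $k$ if $y\in Z\cap(\Out_k\cup\In_k)$, and rank $-1$ otherwise. An edge of rank $-1$ is assigned one of its endpoints. An edge $\delta$ of rank $k\ge0$ lies, together with its assigned vertex, in the finite subtree $\delta\gamma_k^{-1}T_k$. By (R4), all other edges of this subtree have rank less than $k$. By descending induction on the rank, every finite subtree therefore lies in a finite subtree that contains the assigned vertices of all its edges. Such a subtree has one more vertex than it has edges, so it contains at most one unassigned vertex. Hence $F=\gamma^{-1}F$.
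\end{proof}

\subsection{Following a ribbon}
We build routes one step at a time. Each instance of (R1)--(R5) will be deduced from strict inequalities and from disjointness of compact sets: for (R2) through \eqref{eq-close}, and for (R3) through the hypotheses of Lemma~\ref{lem-cross}. Once obtained, it therefore persists under small changes of $s$.

Suppose that $g_0,\dots,g_{k+2}$ and $m_0,\dots,m_{k-1}$ have been chosen. Write $a_l$ for the repelling point of $g_l$, and suppose that $\eta_k(\infty)=a_k$. Put $C_l=\gamma_l(\ell)$ for $l\le k$. We \emph{predict} three more circles. For $l=k,k+1$, let $C_{l+1}$ be the circle through $\gamma_{l-1}(a_{l+1})$ such that $\gamma_{l-2}^{-1}(C_l,C_{l+1})$ is a $g_l$-pair. Define $C_{k+3}$ in the same way, using a chosen point $y_{k+3}\in C_{k+1}\cap O_{k+3}$ in place of $\gamma_{k+1}(a_{k+3})$.

\begin{defn}
These data form a \emph{route of length $k$ following a ribbon} if (R1)--(R5) hold wherever they are defined, and the following hold.
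\begin{itemize}
\item[(F1)] The circles $C_l$, $\max(0,k-2)\le l\le k+3$, are admissible, and $\ol N_l\subset O_l$ for those $l$ for which $N_l$ is defined. The three predicted pairs are skew and fit their switches.
\item[(F2)] The width and circle of $\eta_k$, and the point $q=\gamma_{k-2}^{-1}\gamma_{k-1}(a_{k+1})$, satisfy the hypotheses of Lemma~\ref{lem-cross}, with $\epsilon'$ small enough for (R5). For $\max(0,k-2)\le l\le k$, the closure of $\gamma_l(Z)$ misses $\cR_{l+4}$ and meets $C_{l+2}\cup C_{l+3}$ only in $\ol N_{l+2}$.
\item[(F3)] $\cR_{k-2}$ lies in $\Omega(F)$ and embeds in $V$. The set $[\cR_{k+1}]$ misses the zones $[K_l]$ with $l\ge k$, and the closures of $[D^+\sm Z]$, $[D^-]$, $p(Z\cap\Out_l)$ for $l<k-2$, and $p(Z\cap\In_l)$ for $l<k$. No tip $\delta(\infty)$ of an edge $\delta$ of $T_k$ lies in $\cR_{k+1}\sm N_k$.
\end{itemize}
There is one exception to (F3). The switches $g_0,g_1$ lie on $Z$ itself, so the circles of index $0,1,2$ cross $Z$ and meet $K_0\cup K_1$. We require instead that they lie in $E\sm D^+$ outside $N_0\cup N_1$. This serves the same purpose, since $E$ embeds in $V$ and misses every $K_l^\circ$.
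\end{defn}

\begin{lemma}\label{lem-start}
Given a compact set $V_0\subset V$, there are a ribbon, a ball $D^+$ and an orientation-preserving $s_0$ with a route of length $0$, such that $V_0$ misses the images in $V$ of the ribbon, the three zones, $D^+\sm Z$, $D^-$ and $S_0$.
\end{lemma}

\begin{proof}
Take a ribbon along a straight segment, with centres $y_k$. Move it by a similarity so that it is very large, far from $V_0$, and $y_0,y_1\in\ell$. Compared with the ribbon, $Z$ is then very thin. So Lemma~\ref{lem-aim}, with $\ell$ in the role of $C_{-2}$ and $C_{-1}$, provides switches $g_0,g_1$ near $y_0,y_1$. Their zones are far from each other and from $V_0$. Now take $R_+$ large.

Let $C_0$ be the circle through $y_{-1},a_0,y_2$. Choose an orientation-preserving $u$ with $u(\ell)=C_0$, $u(0)=y_{-1}$ and $u(\infty)=a_0$, and put $s_0(x)=u(\kappa x)$. As $\kappa\to0$, the width of $s_0$ tends to $0$, the ball $D^-$ shrinks to $y_{-1}$, and $s_0^{-1}(y_2)\to\infty$. Lemma~\ref{lem-aim} provides $g_2$, and all the conditions hold for small $\kappa$.
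\end{proof}

\begin{prop}\label{prop-step}
Let $s$ depend smoothly on a parameter $\theta$. Suppose that at $\theta_k$ we have a route of length $k$ following a ribbon, and that $\theta\mapsto\eta_k(\infty)$ is a submersion there. Then arbitrarily near $\theta_k$ there is $\theta_{k+1}$ at which the route extends to length $k+1$ and $\theta\mapsto\eta_{k+1}(\infty)$ is a submersion.

We can make $\wid(\gamma_{k+1})$ arbitrarily small, and also $\chi$ on $Z\cap\Out_{k+1}$ and, at the next step, on $Z\cap\In_{k+1}$. The new zone $[K_{k+3}]$ can be made to miss any given compact set.
\end{prop}

\begin{proof}
Use coordinates in which $g_k(y)=\lambda y$, and put $q(\theta)=\gamma_{k-2}^{-1}\gamma_{k-1}(a_{k+1})$. By the implicit function theorem, the equation
\[
\eta_k(\infty)-\lambda^{-m}q(\theta)=0
\]
has solutions $\theta^{(m)}\to\theta_k$ at which its left side is a submersion. With $m_k=m$, this says that $\eta_{k+1}(\infty)=a_{k+1}$ and that $\theta\mapsto\eta_{k+1}(\infty)$ is a submersion. We show that $\theta_{k+1}=\theta^{(m)}$ works for large $m$.

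By Lemma~\ref{lem-cross}, $\gamma_{k+1}(\ell)$ converges to the predicted circle $C_{k+1}$ and $\wid(\gamma_{k+1})\to0$. The maps $\gamma_{k+1}$ converge, uniformly on compact subsets of $\R^n$, to the attracting point of $\hat g_k$, which lies in $N_k$. So $Y_{k+1}$ eventually contains any given compact subset of $\R^n$, and (R1) follows.

Apply Lemma~\ref{lem-aim} to $u=\gamma_{k+1}$, the point $y_{k+3}$, and a point $y_{k+4}$ of $C_{k+2}\cap O_{k+4}$. It gives a switch $g_{k+3}$ whose zone leaves every compact subset of $V$, because $\gamma_{k+1}^{-1}(y_{k+3})\notin Y_{k+1}$. The new predictions for $C_{k+2}$ and $C_{k+3}$ converge to the old ones, so (F1) holds. The pair $(C_{k+1},C_{k+2})$ and the bound required in (R5) do not degenerate as $m\to\infty$, whereas $\wid(\gamma_{k+1})\to0$. Together with (G) and Lemma~\ref{lem-cross}(3), this gives (F2), (R5) and the assertions about $\chi$. Condition (R3) follows from (F2) and (F3) for $k$ and from the choice of the new zone.

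For (R2), by \eqref{eq-close} the set $S_{k+1}$ lies in a shrinking neighbourhood of $C_{k+1}$. By (F3) we need only consider the tubes $\gamma_l(Z)$ with $k-2\le l\le k$. The circle $C_{k+1}$ meets the first two of these only in the gates $N_k$ and $N_{k+1}$, which it leaves laterally and which are excluded from $S_{k+1}$. By Lemma~\ref{lem-cross}(1), $\gamma_{k+1}(Z^+)$ misses $\gamma_k(Z^+)$ for all large $m$. So $C_{k+1}$ misses the interior of $\gamma_k(Z^+)$. It also misses the tip of $\gamma_k$, and hence the closure of $\gamma_k(Z)$.

For (R4), first let $\delta=\hat g_k\delta_1$, where $\delta_1\ne\gamma_k$ is an edge of $T_k$. Then $\delta^{-1}\gamma_{k+1}=\delta_1^{-1}\gamma_k$, and the claim follows from (R4) for $k$. Next let $\delta$ be an edge of $T_k$. The image of $(\ol Z\cup\{\infty\})\sm Y_{k+1}$ under $\gamma_{k+1}$ approaches $C_{k+1}\sm N_k$, which misses $\delta(\infty)$ by (F3). Its image under $\delta^{-1}$ is therefore bounded independently of $m$, and so lies in $Y_{k+1}$ for large $m$.

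It remains to check the statement about tips in (F3). By (R4), the tip of an edge $\delta_1\ne\gamma_k$ of $T_k$ differs from $\gamma_k(\infty)$, which at $\theta_k$ is the repelling point of $\hat g_k$. So the tip of $\hat g_k\delta_1$ lies in $N_k$ for large $m$, and $N_k$ misses $\cR_{k+2}$. The tip of $\gamma_{k+1}$ lies in $N_{k+1}$.
\end{proof}

\section{Necklaces}\label{sec-necklace}

\subsection{A tree of balls}
Since $\Omega(F)$ is connected, there is an embedded rose in $V$, with vertex in $[E]$, whose loops represent a basis of $F$. Apply Lemma~\ref{lem-start} with this rose as $V_0$. Let $V'$ be the complement in $V$ of the closure of
\[
[D^+\sm Z]\cup[D^-]\cup p(Z\cap\Out_0).
\]
It is connected. Join the vertex of the rose to a point of $\partial D^+\sm Z^+$, and to the image of that point in $\partial D^-$, by two arcs in $V'$ that avoid $\cR_1$ and the three zones.

Cover the resulting graph by a chain of small round balls, and lift it to $\Omega(F)$. We get a tree $\cS_0$ with a free $F$-action, and an open ball $B_v$ for each vertex. We arrange the following.
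\begin{itemize}
\item Balls of non-adjacent vertices have disjoint closures.
\item For each edge $e=[v,w]$ there is $\beta_e\in(\frac\pi2,\pi)$ such that $B_v=\{0<\varphi<\pi\}$ and $B_w=\{\beta_e<\varphi<\pi+\beta_e\}$. Here $\varphi$ is an angular coordinate about the sphere $\Sigma_e=\partial B_v\cap\partial B_w$.
\item The last two balls on the first arc are mirror images in $\partial D^+$. The last two on the second arc are their images under $s_0$. Up to $F$, no other closed ball meets $D^+\sm Z$ or $\ol{D^-}$.
\end{itemize}
The first two conditions are obtained by slightly enlarging a chain of tangent balls. By the third, the $\Delta$-translates of $\cS_0$ glue along their terminal edges to an abstract tree $\cS$, with a free cocompact $\Delta$-action and an equivariant family of balls $B_v$. Every vertex of $\cS$ is a translate of a vertex of $\cS_0$ that is not a leaf. We do not yet claim that distant balls of $\cS$ are disjoint.

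Next we make the necklace arithmetic. Identify $SO_0(n,1)$ with the orientation-preserving stabilizer of a fixed ball. Call an element \emph{rational} if it is defined over $\mathbb Q(\sqrt2)$, for the form in Theorem~\ref{thm-quoted}(2). Rational elements are dense and commensurate the uniform lattice $G$ of that theorem. Let $\Rot(\beta)$ be the rotation about the boundary of the hyperplane $\{x_n=0\}$. It commutes with the subgroup $G_0<G$ preserving each side of that hyperplane, and $G_0$ is cocompact on the hyperplane.

Choose, equivariantly, orientation-preserving maps $\iota_v$ from the fixed ball to $B_v$. For $e=[v,w]$ we have
\[
\iota_v^{-1}\iota_w=a_e\Rot(\beta_e)\,a_e',\qquad a_e,a_e'\in SO_0(n,1),
\]
and we may take $a_e=a'_e=1$ on the terminal edges. The infinitesimal rotations about any open set of codimension two spheres span the Lie algebra of $\Mob$. So, using enough balls and perturbing them, we may assume that the rotations about the $\Sigma_e$ span it along each loop and each of the two arcs, not counting terminal edges. The product of the transitions along each such chain is then a submersion in the angles. Replace all $a_e,a_e'$ by nearby rational elements, and adjust the angles to restore each product. This moves the balls slightly, and changes neither $F$, nor $s_0$, nor the terminal pairs of balls.

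Finally, let $\theta$ be the tuple of non-terminal angles along the second arc, and let $\theta_0$ be its present value. Varying $\theta$ bends this arc and gives a family $s(\theta)$, with $s(\theta_0)=s_0$, that is a submersion to $\Mob$. In particular $\theta\mapsto\eta_0(\infty)$ is a submersion. Everything attached to a vertex below moves rigidly with its ball, and $\theta$ is always near $\theta_0$.

\subsection{Vertex groups}
Let $B_v^*=S^n\sm\ol B_v$, and let $\mu_v$ be the density of its hyperbolic metric. Put $\mu_v=\infty$ on $\ol B_v$. For an edge $e=[v,w]$ let $H_e\subset B_v^*$ be the hyperplane bounded by $\Sigma_e$, and let $d_e$ be the signed distance from it, negative on the side contained in $B_w$. In $B_v^*$ the condition $\mu_v\ge\mu_w$ reads $d_e\ge r_e$, for some $r_e>0$. Fix $r_0$ larger than all $r_e$.

Choose, equivariantly, slightly larger open balls $U_v\supset\ol B_v$ whose closures, for $v\in\cS_0$, retain all the disjointness properties of the necklace. Choose constants $c_0\in(0,1]$ and $c_2\ge1$ with
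\begin{equation}\label{eq-const}
\|s'\|\ge c_0\ \text{ on }\Out_0,\qquad\mu_v\le c_2\mu_F\ \text{ outside }U_v\quad(v\in\cS_0),
\end{equation}
and put $c_1=2Ac_2/c_0$. Let $J_v\subset B_v^*$ be a compact set containing $S^n\sm U_v$, a point of each level set $\{d_e=r_0\}$, and all the sets $\{d_e\le r_0\}\cap\{d_{e'}\le r_0\}$ with $e\ne e'$. Then choose closed balls $U'_v\subset U_v$, with $\ol B_v$ in their interiors, so thin that for $v\in\cS_0$
\begin{equation}\label{eq-shell}
\mu_v>c_1\mu_F\ \text{ on }U'_v,
\end{equation}
and $U'_v$ misses the compact sets $J_u\cap\ol U_u\cap\bigcap_{e\ni u}\{d_e\ge r_e\}$, $u\in\cS_0$.

By a \emph{fundamental domain} we mean an open set whose translates are disjoint and have dense union.

\begin{lemma}\label{lem-vertex}
There are $\Delta$-equivariant families of discrete groups $\Gamma_v$, $\Gamma_e$ and open sets $P_v$, $P_e$ with the following properties. Here $Q_v=S^n\sm P_v$ and $Q=\bigcup_{v\in\cS_0}[Q_v]$.
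\begin{enumerate}
\item $\Gamma_v$ acts cocompactly on a convex set $X_v\subset B_v$, bounded by disjoint hyperplanes. These are the translates of the hyperplanes spanned by the $\Sigma_e$, $e\ni v$, which are pairwise inequivalent and have stabilizers $\Gamma_e$. The group $\Gamma_e$ commutes with the rotations about $\Sigma_e$.
\item $P_v$ is a fundamental domain for $\Gamma_v$ on $B_v^*$, and $P_e$ is one for $\Gamma_e$ on $S^n$. We have $Q_v\subset U'_v$, and $Q_v\cap Q_w\cap P_e\subset\ol B_v\cap\ol B_w$ for $e=[v,w]$.
\item The set $P_v^\flat=P_v\cap\bigcap_{e\ni v}\{d_e\ge r_e\}$ is relatively compact in $B_v^*$, and lies in $P_w$ for each neighbour $w$ of $v$.
\item $V'\sm Q$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r>r_0$ so large that each set $\{d_e<r\}\subset B_v^*$ contains $S^n\sm U'_v$ and meets all $H_{e'}$, $e'\ni v$. These sets are wedges about $\Sigma_e$. For large $r$ the two wedges at the ends of $e=[v,w]$ cover the complement of $\ol B_v\cap\ol B_w$, and the one at $w$ contains $\{d_e\ge r_e\}\subset B_v^*$.

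Let $\Gamma_e$ be the conjugate by $\iota_va_e$ of a subgroup of finite index in $G_0$. By rationality we may assume that it lies in $\iota_vG\iota_v^{-1}$ and in $\iota_wG\iota_w^{-1}$. Let $P_e\subset S^n\sm\Sigma_e\cong\HH^{n-1}\times S^1$ be the product of a Dirichlet domain with $S^1$. By residual finiteness we can make $P_e$ contain any compact subset of $S^n\sm\Sigma_e$. We make it contain, for both endpoints $v$ and all other edges $e'\ni v$, the sets
\[
S^n\sm U'_v,\qquad\{d_{e'}<r\},\qquad\{d_{e'}\le d_e\}.
\]

If the $\Gamma_e$ are deep enough, ping-pong shows that those with $e\ni v$ generate a convex cocompact free product. It also shows that a translate of some $H_{e'}$ within $2r$ of $H_e$ is a $\Gamma_e$-translate of $H_{e'}$. By Theorem~\ref{thm-quoted}(2), the $2r$-neighbourhood of the union of the hypersurfaces $H_e/\Gamma_e$ embeds in a closed hyperbolic manifold. Cut this manifold along these hypersurfaces, keep the component on their positive sides, and turn its other boundary components into mirrors. Let $\Gamma_v$ be the orbifold fundamental group. It satisfies (1). We identify $X_v$ with its mirror image in $B_v^*$. It is still true that a boundary hyperplane within $2r$ of $H_e$ is a $\Gamma_e$-translate of some $H_{e'}$.

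Let $P_v$ be the set of $x\in B_v^*\cap\bigcap_{e\ni v}P_e$ such that every boundary hyperplane of $X_v$ minimizing the signed distance from $x$ is one of the $H_e$. If $x,\gamma x\in P_v$, then $\gamma$ preserves some $H_e$, so $\gamma\in\Gamma_e$ and $\gamma=1$. A generic point has a unique minimizer. We can move the minimizer to some $H_e$ and then the point into $P_e$, and it then lies in all $P_{e'}$. So $P_v$ is a fundamental domain.

Suppose that $x\in P_e$ and $d_e(x)<r$. A minimizer other than $H_e$ has the form $\gamma H_{e'}$ with $\gamma\in\Gamma_e$. Then $\gamma^{-1}x\in\{d_{e'}<r\}\subset P_e$, so $\gamma=1$. Thus
\[
P_e\cap\{d_e<r\}\subset P_v\subset P_e.
\]
With the choice of $r$, this gives (2) and the inclusion in (3). Relative compactness in (3) follows from (1).

For (4), the set $V'\sm\bigcup[U'_u]$ is the complement of a regular neighbourhood of a graph. So it is connected, and it misses $Q$. Let $[x]\in V'\sm Q$ lie in some $[U'_u]$, and choose $v\in\cS_0$ maximizing $\mu_v(x)$. By \eqref{eq-const} and \eqref{eq-shell}, $x\in U_v$. The vertex $v$ is not a leaf, since $[x]\in V'$, and so $x\in P_v^\flat$. Let $H_e$ be a minimizer for $x$. Move $x$ perpendicularly to $H_e$ until $d_e=r_0$, and then inside the connected set $P_e\cap\{d_e=r_0\}$ towards $J_v$. Stop on first reaching $J_v$. Until then the path stays in $P_v^\flat\cap U_v$, and it projects into $V'\sm Q$ by (3). Its endpoint lies in no $U'_u$.
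\end{proof}

By (3) there is $c_3$ with
\begin{equation}\label{eq-c3}
\mu_v\le c_3\mu_F\ \text{ on }P_v^\flat\qquad(v\in\cS_0).
\end{equation}

\section{Degenerate groups}\label{sec-main}

\subsection{A dense route}

\begin{prop}\label{prop-dense}
There are a parameter $\theta$ and a route for $s(\theta)$ such that:
\begin{enumerate}
\item $Q$ misses all $K_k^\circ$, and all $[S_k]$ with $k\ge1$. For $v\in\cS_0$, the set $[U_v]$ misses $p(Z\cap(\Out_0\cup\In_0))$.
\item $\chi<1/c_3$ on $Z\cap(\Out_k\cup\In_k)$ for $k\ge1$.
\item $Q\cup p(\R^n)$ contains a dense open subset of $V$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with the route of length $0$ and apply Proposition~\ref{prop-step} repeatedly. We keep the remaining ribbon and the new zones disjoint from $Q$, and make $\chi$ small enough for (2). At each step we choose a compact neighbourhood of $\theta_k$, inside the previous one, on which (1), (2) and (R1)--(R5) hold as far as they have been established. A point $\theta$ in all these neighbourhoods gives a route satisfying (1) and (2).

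For (3), we go through a countable basis of $V$. Given a basic open set $U$, it suffices to arrange in finitely many steps that $U$ meets the interior of one of the sets $[Q_v]$, $[D^+\sm Z]$, $[D^-]$, $p(Z\cap\Out_l)$ or $p(Z\cap\In_l)$. This is an open condition on $\theta$, which we then retain.

At stage $k$ call a point of $V$ \emph{free} if it lies outside $Q$ and outside the closure of $p(Y_k\cup\Out_k\cup(D^+\sm Z))$. The free set is connected. Indeed, it is obtained from $V'\sm Q$ by removing in turn the closures of
\[
p(Z\cap\In_0),\quad p(Z\cap\Out_1),\quad\dots,\quad p(Z\cap\Out_k).
\]
The images of the lines in $Z^+$ parallel to $\ell$ cross the boundaries of the gates transversally. So each of these sets is a tubular neighbourhood of two arcs. By (R2) and (R3), the corresponding part of $Z^+$ gives an embedded collar for it in the set that was free before.

If $U$ contains no free point, we are done. Otherwise join the end $z$ of the ribbon, which is free by (F2) and (F3), to $U$ by an embedded arc of free points that leaves $z$ straight ahead. Continue along the old ribbon, choosing all new zones disjoint from this arc. If a new piece of tube meets $U$, we are done. If it meets the arc, push the arc off it inside its collar. This happens only finitely often and leaves the arc unchanged near $z$. For there are only three zones that were chosen before the arc and not yet used, and the remaining circles converge to $z$ from behind.

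After finitely many steps the arc is free, misses the unused zones, and meets $[\cR_{k-2}]$ only at $z$. Lift it to $\Omega(F)$ and perturb it off the finitely many tips of edges of $T_k$. Prolong the ribbon along it, keeping enough old balls and staying near enough to the arc to preserve (F1)--(F3). The new ribbon ends in $U$. After finitely many further steps, some $p(Z\cap\Out_l)$ lies in $U$.
\end{proof}

\subsection{The domain of discontinuity}
Fix $\theta$ and a route as in Proposition~\ref{prop-dense}. Let $\Gamma_\cS$ be the amalgam of the groups $\Gamma_v$ along the $\Gamma_e$ over the tree $\cS$, and let $\Gamma=\Gamma_\cS\rtimes\Delta$. Glue the compact orbifolds $X_v/\Gamma_v$, $v\in\cS/\Delta$, along their boundaries by the rotations about the $\Sigma_e$. The result is a closed hyperbolic $n$-orbifold with fundamental group $\Gamma$. Thus $\Gamma$ is a uniform lattice in $\Isom(\HH^n)$.

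The group $\Gamma$ also acts on $S^n$, through the given actions of $\Delta$ and the $\Gamma_v$. Each vertex of its Bass--Serre tree $\widetilde\cS\supset\cS$ carries a ball $\gamma B_v$. Let $\Omega$ be the union of these balls.

\begin{theorem}\label{thm-final}
The action of $\Gamma$ on $S^n$ is discrete and faithful, $\Omega$ is equivariantly homeomorphic to $\HH^n$, and $\Omega(\Gamma)=\Omega$.
\end{theorem}

\begin{proof}
Below, a \emph{generic} point is one outside a suitable countable $\Gamma$-invariant union of nowhere dense sets.

\medskip
\noindent\emph{Step 1: $Q_u\cap Q_v=\emptyset$ for distinct non-adjacent $u,v\in\cS$.}
Let $x\in Q_v$. We claim that there is $\gamma\in\Delta$ with $v\in\gamma\cS_0$ and $[\gamma^{-1}x]$ outside the image of $p$. We may assume that $v\in\cS_0$ is not a leaf. By Proposition~\ref{prop-dense}(1), $\gamma=1$ works unless, up to $F$, the vertex $v$ is adjacent to a leaf and $x$ lies in $D^+$ or in $D^-$. In these two cases $\gamma=s^{-1}$ and $\gamma=s$ work, respectively.

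If also $x\in Q_u$, Proposition~\ref{prop-comb} shows that $u$ and $v$ lie in the same translate of $\cS_0$. There the balls $U_u$ and $U_v$ meet only if $u$ and $v$ are equal or adjacent.

\medskip
\noindent\emph{Step 2: the balls of distinct non-adjacent vertices of $\widetilde\cS$ are disjoint.}
For $y\in S^n$ choose a vertex $v(y)\in\cS$, with $y\in Q_{v(y)}$ if there is such a vertex. Fix a generic $x$, and orient $\widetilde\cS$ as follows. Each edge can be written uniquely as $\gamma e$ with $e\subset\cS$, $\gamma\in\Gamma_\cS$ and $y=\gamma^{-1}x\in P_e$. Orient it towards $\gamma v(y)$. Suppose that $e=[v,w]$ and that $\gamma e$ points away from $\gamma v$. Then either $y\in P_v$, or $y\in Q_v\cap Q_w$ by Step 1. In the second case $y\in B_v\cap B_w$, by Lemma~\ref{lem-vertex}(2) and genericity.

Each vertex has at most one outgoing edge. To see this we may take the vertex to be $v\in\cS$, with outgoing edges $\gamma e$ and $\gamma'e'$ written as above, so that $\gamma,\gamma'\in\Gamma_v$. If $x\notin B_v$, then $\gamma^{-1}x$ and $\gamma'^{-1}x$ lie in $P_v$. So $\gamma=\gamma'$, and then $e=e'$. If $x\in B_v$, then $x$ lies in both neighbouring balls. Since $\beta_e>\frac\pi2$, distinct neighbours meet $B_v$ in distinct components of $B_v\sm X_v$. So the two edges agree.

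It follows that $\widetilde\cS$ has at most one sink. The vertices whose balls contain $x$ span a subgraph of valence at most one, and no oriented edge leaves this subgraph. Each of its components therefore contains a sink. So there is at most one component, which proves Step 2.

Consequently $\Omega$ is assembled from the translates of the $X_v$ and of the wedges $\{\frac\pi2\le\varphi\le\frac\pi2+\beta_e\}$, in the pattern of $\widetilde\cS$. In other words, it is obtained from $\HH^n$ by equivariantly replacing each gluing hyperplane by its product with an interval. So $\Omega$ is equivariantly homeomorphic to $\HH^n$. In particular the action is discrete and faithful, and $\Omega\subset\Omega(\Gamma)$.

\medskip
\noindent\emph{Step 3: $\Omega$ is dense.}
Suppose that $W=S^n\sm\ol\Omega$ is non-empty. It is an invariant open subset of $\Omega(\Gamma)\subset\Omega(F)$. On $W$ we compare $\mu_\Gamma$ with the invariant density
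\[
\nu=\sup_{u\in\widetilde\cS}\mu_u.
\]
This supremum is attained, because by Step 2 only finitely many balls exceed any given radius. Fix a generic orbit in $W$. By Proposition~\ref{prop-dense}(3), each of its points projects to $Q$ or to the image of $p$. The ratio $\nu/\mu_\Gamma$ is constant on the orbit, and we estimate it in two ways. By invariance of the densities,
\begin{equation}\label{eq-ratio}
\frac{\mu_F(x)}{\mu_\Gamma(x)}=\chi(y)\,\frac{\mu(y)}{\mu_\Gamma(y)}\le\chi(y)\qquad\text{whenever }[x]=[h_y(y)].
\end{equation}

First we show that $\nu\le c_2\mu_\Gamma$. Choose $x$ in the orbit with $\nu(x)=\mu_v(x)$ and $x\in P_v$, where $v\in\cS_0$ is not a leaf. Then $x\in P_v^\flat$. If $x\notin U_v$, the claim follows from \eqref{eq-const}. If $x\in U_v$, then $[x]\notin Q$ by Lemma~\ref{lem-vertex}(3). Also $[x]$ is in neither $[D^+\sm Z]$ nor $[D^-]$, since the terminal pairs of balls are symmetric in $\partial D^\pm$. By Proposition~\ref{prop-dense}, $[x]=p(y)$ for some $y\in Z$ with $\chi(y)<1/c_3$. Now \eqref{eq-c3} and \eqref{eq-ratio} give $\mu_v(x)\le\mu_\Gamma(x)$.

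Next we show that $\nu>c_2\mu_\Gamma$, which is a contradiction. Choose $x$ in the orbit with $\mu_F(x)>\frac12\mu_\Gamma(x)$. If $[x]\in Q$, the claim follows from \eqref{eq-shell}. Otherwise $[x]$ lies in the image of $p$. By \eqref{eq-ratio} and (R5) it is not in $p(Y_0\cup Z)$. So after applying an element of $F$ we have $x\in D^+\sm Z$, and Lemma~\ref{lem-tube}(3) gives
\begin{equation}\label{eq-max}
\mu_\Gamma(x)<A\mu(x).
\end{equation}
Since $\|\gamma'(x)\|\le\mu(\gamma x)|\gamma'(x)|$, the point $x$ is close for every $\gamma\in\Delta$. It lies in some $\Out_k$ or $\In_k$, and accordingly $[h_x(x)]$ lies in $[S_k]$ or in $K_k^\circ$.

If $[h_x(x)]\in Q$, then $x\in\Out_0$. By \eqref{eq-const}, \eqref{eq-shell} and \eqref{eq-max},
\[
\nu(x)\ge c_1\mu_F(sx)|s'(x)|\ge c_1c_0\ge c_1c_0\mu(x)>2c_2\mu_\Gamma(x),
\]
as claimed. It remains to exclude the case $[h_x(x)]=p(y)$. By (R2) and (R3), $y$ then lies in $Z\cap D^+$, and there are three possibilities:
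\begin{enumerate}
\item[(a)] $y\in\Out_{l+1}\cup\In_{l+1}$ and $x\in Y_l\cup\Out_l$, for some $l$;
\item[(b)] $x,y\in\Out_k$;
\item[(c)] $x,y\in\In_k$.
\end{enumerate}
Applying \eqref{eq-ratio} at the point $h_x(x)$, once with $y$ and once with $x$, gives
\[
\chi(y)\ge\chi(x)\,\mu(x)/\mu_\Gamma(x)>\|h_x'(x)\|/A.
\]
By (R5) this excludes (a). In case (b) we get $x=y$, because $S_k$ embeds in $V$. This is impossible, since $x\notin Z$.

In case (c) we have $y=\delta x$, where $\delta=\eta_k^{-1}g_k^i\eta_k$ and $i\ne0$. The ball of radius $4AR$ about $y$ lies in $Z^+$. By Lemma~\ref{lem-cross}(1), its image under $\delta^{-1}$ misses $Z^+$, and in particular misses $\infty$. So this image contains the ball of radius $2AR/|\delta'(x)|$ about $x$, and that radius is less than $|x^\perp|$. Since $1\le R\le|x^\perp|$, we obtain
\[
\mu_\Gamma(x)\ge\mu(y)|\delta'(x)|\ge\frac{2AR}{(1+R^2)|x^\perp|}\ge\frac A{|x^\perp|^2}>A\mu(x).
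\]
This contradicts \eqref{eq-max} and completes Step 3.

Finally, $\Omega/\Gamma$ is compact, so $\Omega$ is closed in $\Omega(\Gamma)$. Being dense, it equals $\Omega(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Selberg's lemma, $\Gamma$ has a torsion-free orientation-preserving subgroup of finite index. This subgroup is the fundamental group of a closed hyperbolic $n$-manifold, and it has the same domain of discontinuity as $\Gamma$.
\end{proof}

\section{Consequences and questions}\label{sec-further}

\begin{cor}\label{cor-final}
Let $M$ and its representation be as constructed above.
\begin{enumerate}
\item $M$ has a flat conformal structure whose developing map is injective and whose image is a dense quasiconformal ball in $S^n$.
\item The representation is geometrically infinite. Its limit set does not separate $S^n$ and has Hausdorff dimension $n$.
\end{enumerate}
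\end{cor}

\begin{proof}
The homeomorphism $M\to\Omega/\pi_1(M)$ from Step 2 can be taken bi-Lipschitz, so its lift $\HH^n\to\Omega$ is quasiconformal. This gives (1).

The group $F_0$ contains parabolic elements, coming from the cusp of the $3$-manifold. Since $\pi_1(M)$ contains no $\Z^2$, they give cusps of rank one. In a geometrically finite group such a cusp makes the quotient of the domain of discontinuity non-compact. So the group is geometrically infinite. Chang--Qing--Yang \cite{CQY} proved that a non-elementary Kleinian group with non-empty compact $\Omega(\Gamma)/\Gamma$ is geometrically finite unless its limit set has Hausdorff dimension $n$. This gives (2).
\end{proof}

We used $n\ge4$ in Propositions~\ref{prop-F0} and~\ref{prop-switches}. There the limit set of $F_0$ lies in a proper subsphere, so it does not separate and circles can avoid it. For $n=3$ a different tube group would be needed. We end with the cases that our method leaves open.

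\begin{question}
Is there a singly degenerate group acting on $S^3$? For $n\ge3$, is there one without parabolic elements? Can the fundamental group of a closed hyperbolic $n$-manifold, $n\ge3$, act discretely and faithfully on $\HH^{n+1}$ with limit set all of $S^n$?
\end{question}

\end{document}
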